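\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rn}{{\mathbb{R}^n}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\med}{\operatorname{med}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\II}{\mathrm{I\!I}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Isoperimetric half-spaces and Moser type inequalities]{Isoperimetric half-spaces and extremals for Moser type inequalities in product probability spaces}
\author{Claude}
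\date{Autonomous unpublished manuscript}

\begin{abstract}
The isoperimetric problem for sets of small measure is solved in products of
probability measures with tails strictly between the exponential and the
Gaussian ones, such as $e^{-|t|^p}$ with $1<p<2$. The minimizers are exactly the
coordinate half-spaces, in a range of measures that does not depend on the
dimension. Optimal constants and extremals in Moser type inequalities for these
spaces follow.
\end{abstract}

\maketitle

\section{Introduction and main results}

Moser \cite{Mos} found the largest $\alpha$ for which
$\int_\Omega e^{\alpha|u|^{n'}}\d x$ is bounded on the unit ball of
$W^{1,n}_0(\Omega)$. The supremum is attained at this constant
\cite{CC,Flu,Lin}, and a computer-assisted proof that the extremal in a disk is
unique up to sign has recently appeared \cite{LS}. Cianchi, Musil and Pick
developed the corresponding theory for the Gauss measure. They identified the
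optimal constants in \cite{CMP1}, and proved in \cite{CMP2} that extremals exist
and are functions of one variable.

The Gaussian results depend on an exact solution of the isoperimetric problem:
half-spaces minimize Gauss perimeter at given measure \cite{Bor,ST}, and no
other set does \cite{CK}. This paper asks what remains of that fact, and of the
theory built on it, for product measures that are not Gaussian.

Let $\psi\colon\R\to\R$ be an even continuous function such that
$\d\mu=e^{-\psi}\d t$ is a probability measure. The product measure $\mu^n$ on
$\rn$ has density $e^{-\Psi}$, where $\Psi(x)=\psi(x_1)+\dots+\psi(x_n)$. The
perimeter of a measurable set $E\subset\rn$ is
\[
 P(E)=\int_{\partial^*E}e^{-\Psi}\,\d\HH^{n-1},
\]
where $\partial^*E$ is the reduced boundary, and $P(E)=\infty$ if $E$ is not of
locally finite perimeter. Sets that differ by a null set are identified. Put
\[
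 \Phi(t)=\mu((t,\infty))\quad\text{for $t\in\R$},\qquad
 I(s)=e^{-\psi(\Phi^{-1}(s))}\quad\text{for $s\in(0,1)$},
\]
and $I(0)=I(1)=0$. A \emph{coordinate half-space} is a set $\{\pm x_j>t\}$. If
its measure is $s$, its perimeter is $I(s)$.

One cannot expect such sets to be optimal for every measure $s$, since Bobkov
and Houdr\'e showed that this property characterizes Gaussian measures
\cite{BH1}. The theory has therefore concentrated on estimates up to constants.
Following work of Talagrand \cite{Tal} and of Bobkov and Houdr\'e \cite{BH2},
Barthe, Cattiaux and Roberto \cite{BCR1,BCR2} proved that
\begin{equation}\label{E:BCR}
 P(E)\ge c\,I(\mu^n(E)),
\end{equation}
with $c>0$ independent of $n$, for a wide class of measures between the
exponential and the Gaussian ones. See also \cite{Mil}. The model cases are the
Boltzmann measures $\mu_p$, given by
\begin{equation}\label{E:boltzmann}
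 \psi(t)=\frac{|t|^p}{p}+c_p ,
\end{equation}
with $1\le p\le2$. Inequality \eqref{E:BCR} determines the optimal function
spaces in Sobolev embeddings for these measures \cite{CPS}. It cannot give
optimal constants in exponential inequalities, because the factor $c$ ends up in
the exponent.

Less is known about exact minimizers. Barthe, Bianchini and Colesanti \cite{BBC}
determined when half-spaces are stationary and when they are stable, and
half-spaces of measure $\frac12$ are optimal for certain contractions of the
Gauss measure \cite{BM}. To my knowledge, no isoperimetric set for $\mu_p^n$
with $1<p<2$ had been identified in any dimension $n\ge2$.

The main result of this paper is that the constant in \eqref{E:BCR} is exactly
$1$ for small sets, and that the meaning of ``small'' does not depend on $n$.
Only the tails of $\mu$ matter. We assume that, near $+\infty$,
\begin{equation}\label{E:H1}
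 \text{$\psi$ is smooth,}\qquad \psi''>0,\qquad\text{$\log\psi''$ is convex,}
\end{equation}
and that
\begin{equation}\label{E:H2}
 \lim_{t\to\infty}\psi''(t)=0,\qquad
 \lim_{t\to\infty}\frac{\psi'''(t)}{\psi''(t)}=0 .
\end{equation}
Condition \eqref{E:H1} is a regularity requirement. Condition \eqref{E:H2} says
that $\psi''$ tends to zero, but more slowly than any exponential. Both hold for
\eqref{E:boltzmann} with $1<p<2$. They also hold if, near $+\infty$ and up to an
additive constant, $\psi(t)$ is $t^2/\log t$, $t\log t$ or $\sqrt{1+t^2}$.

\begin{theorem}[Isoperimetric sets]\label{T:iso}
Assume \eqref{E:H1} and \eqref{E:H2}. Then there exists $v_0\in(0,\frac12)$,
depending only on $\psi$, such that
\begin{equation}\label{E:iso}
 P(E)\ge I(\mu^n(E))
\end{equation}
for every $n\ge1$ and every $E\subset\rn$ with
$\mu^n(E)\in(0,v_0]\cup[1-v_0,1)$. Equality holds if and only if $E$ is a
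coordinate half-space.

Moreover, there is a concave function $J$ on $[0,1]$, depending only on $\psi$,
symmetric about $\frac12$ and equal to $I$ on $[0,v_0]$, such that
\begin{equation}\label{E:isoJ}
 P(E)\ge J(\mu^n(E))
\end{equation}
for every $n\ge1$ and every measurable set $E\subset\rn$.
\end{theorem}

A first consequence concerns the concentration of measure. Up to a fixed shift,
no Lipschitz function of any number of variables has a heavier tail than a single
coordinate. Below, $\med(u)$ denotes the median of $u$.

\begin{corollary}[Concentration]\label{C:conc}
Assume \eqref{E:H1} and \eqref{E:H2}. There is a constant $C$, depending only on
$\psi$, such that
\[
 \mu^n(\{u>\med(u)+C+t\})\le\Phi(t)\quad\text{for $t\ge0$,}
\]
for every $n\ge 1$ and every $1$-Lipschitz function $u\colon\rn\to\R$.
\end{corollary}

Theorem~\ref{T:iso} also carries the results of \cite{CMP1,CMP2} over to the
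Boltzmann measures. Let $1<p<2$ and $p'=\frac p{p-1}$. For $\beta>0$, write
$\exp^\beta(t)=e^{t^\beta}$ and let $\Exp^\beta$ be the convex envelope of
$\exp^\beta$ on $[0,\infty)$. Given $M>1$, consider weakly differentiable
functions $u\colon\rn\to\R$ such that
\begin{equation}\label{E:grad}
 \int_\rn\Exp^\beta(|\nabla u|)\,\d\mu_p^n\le M
\end{equation}
and
\begin{equation}\label{E:norm}
 \operatorname{m}(u)=0,
\end{equation}
where $\operatorname{m}$ is either the mean value or the median. Set
\[
 q=\frac{p\beta}{p+\beta},\qquad
 \kappa=p^{-\frac1p}\Bigl(1+\frac p\beta\Bigr),\qquad
 \delta_*=\frac{(p-1)\beta^2}{(p+\beta)(p+\beta-p\beta)},
\]
with $\delta_*=\infty$ if $\beta=p'$. For $p=2$, these formulas return the
Gaussian values.

\begin{theorem}[Optimal constants]\label{T:moser}
Let $1<p<2$, $0<\beta\le p'$, $M>1$ and $0\le\delta<\delta_*$. There is a
constant $C=C(p,\beta,M,\delta)$ such that
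\begin{equation}\label{E:moser}
 \int_\rn\exp^q(\kappa|u|)\,(1+|u|)^\delta\,\d\mu_p^n\le C
\end{equation}
for every $n\ge1$ and every $u$ satisfying \eqref{E:grad} and \eqref{E:norm}.

Conversely, for every $n\ge1$, the integral in \eqref{E:moser} is infinite for
some $u$ satisfying \eqref{E:grad} and \eqref{E:norm} in each of the following
cases: $\kappa$ is replaced by a larger constant; $\delta>\delta_*$;
$\beta>p'$, $\delta=0$ and $M$ is large enough.
\end{theorem}

\begin{theorem}[Maximizers]\label{T:max}
Let $1<p<2$, $0<\beta\le p'$, $M>1$ and $n\ge1$. Then
\begin{equation}\label{E:sup}
 \sup_u\int_\rn\exp^q(\kappa|u|)\,\d\mu_p^n
\end{equation}
is attained under the constraints \eqref{E:grad} and \eqref{E:norm}. It is also
attained if \eqref{E:norm} is replaced by
\begin{equation}\label{E:supp}
 \mu_p^n(\{u\ne0\})\le v
\end{equation}
for a given $v\in(0,v_0]$. In the latter case the supremum is independent of
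$n$, and every maximizer has the form $u(x)=\pm\phi(\pm x_j)$ for some $j$ and
some non-decreasing function $\phi\geq0$.
\end{theorem}

The proof of Theorem~\ref{T:iso} takes place directly in $\rn$. Let $\nu$ be the
normal to an isoperimetric boundary. We test the second variation of perimeter
with a \emph{single} component $\nu_j$. The result is a concavity estimate for
the isoperimetric profile in terms of the harmonic mean of $\psi''(x_j)$ over
the boundary. If the set is not a coordinate half-space, then $j$ can be chosen
so that $\nu_j$ does not vanish identically and $\nu_j^2$ has average at most
$\frac12$. The first variation then keeps $x_j$ closer to the origin than it
would be on a coordinate hyperplane with the same weighted mean curvature. This
forces the profile to be strictly more concave than $I$, and a barrier argument
concludes the proof. Since only one coordinate is involved, the dimension never
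enters the estimates.

Several ingredients have a history. Components of the normal serve as test
functions in Gauss space in \cite{MR,BBJ}, and in \cite{BJ}, where the symmetric
Gaussian problem is solved for extreme measures. Differential inequalities for
isoperimetric profiles go back to \cite{BP,SZ}, and are used to identify
minimizers in \cite{MN}. A harmonic mean of curvature appears in the spectral gap
estimate of \cite{Vey}. The passage from \eqref{E:moser} with $\delta>0$ to the
existence of maximizers follows the scheme of \cite{CMP2}.

\begin{remark}
Some assumption is needed at each end of the scale. Let
$\varphi\in C_c^\infty(\R)$ satisfy $\int\varphi\,\d\mu=0$, let $\psi$ be smooth
near $t$, and let $E_s=\{x_1>t+s\varphi(x_2)\}\subset\R^2$. Taylor's formula gives
\[
 P(E_s)-I(\mu^2(E_s))=\frac{s^2}{2}e^{-\psi(t)}
 \int_\R\bigl(\varphi'^2-\psi''(t)\varphi^2\bigr)\,\d\mu+o(s^2).
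\]
Thus \eqref{E:iso} fails at the measure $\Phi(t)$ whenever $\psi''(t)$ exceeds
the spectral gap of $\mu$, as observed in \cite{BBC}. This is the case for all
large $t$ if $\psi''\to\infty$. If $\psi''$ has a finite positive limit, it can
be arranged by changing $\psi$ on a bounded interval. At the other end, for
$\mu_1$ and $s=\Phi(t)<\frac14$, the set $\{x_1>t\}\cup\{x_2>t\}$ has measure
$2s-s^2$ and perimeter $2s-2s^2<I(2s-s^2)$. Consequently, for $1\le p<\infty$ and
$n\ge2$, the coordinate half-spaces of all sufficiently small measures are
isoperimetric for $\mu_p^n$ if and only if $1<p\le2$.
\end{remark}

\begin{remark}
The proof does not give the best value of $v_0$, and it does not identify the
minimizers with measure between $v_0$ and $1-v_0$. For this reason, the
description of maximizers in Theorem~\ref{T:max} is obtained only under
\eqref{E:supp}. The logistic measure, for which $\psi'''/\psi''\to-1$, is not
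covered.
\end{remark}

\section{Symmetrization in product spaces}\label{S:symm}

Throughout this section, $\psi$ satisfies \eqref{E:H1} and \eqref{E:H2}, and $J$
and $v_0$ are those of Theorem~\ref{T:iso}. The proof of that theorem, in
Section~\ref{S:iso}, is independent of what is done here. Note that $J>0$ in
$(0,1)$ by concavity, and that $J\le I$, as one sees by applying \eqref{E:isoJ}
to half-spaces.

For a measurable function $u\colon\rn\to\R$, define
\[
 u^\circ(s)=\inf\{t\in\R:\mu^n(\{u>t\})\le s\}\quad\text{for $s\in(0,1)$},
 \qquad u^\bullet(x)=u^\circ(\Phi(x_1))\quad\text{for $x\in\rn$}.
\]
The functions $u$, $u^\circ$ and $u^\bullet$ have the same distribution, and
$\med(u)=u^\circ(\frac12)$. By a Young function we mean a convex function
$A\colon[0,\infty)\to[0,\infty)$ that vanishes at $0$, but not identically. The
next result extends Ehrhard's inequality \cite{Ehr}, and its equality case
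\cite{CK,CMP2}, to functions with small support in $(\rn,\mu^n)$.

\begin{proposition}\label{P:PS}
Let $A$ be a Young function, and let $u$ be weakly differentiable with
$\int A(|\nabla u|)\,\d\mu^n<\infty$. Then $u^\circ$ is locally absolutely
continuous, and
\begin{equation}\label{E:PSJ}
 \int_0^1A\bigl(-u^{\circ\prime}(s)J(s)\bigr)\,\d s\le\int_\rn A(|\nabla u|)\,\d\mu^n .
\end{equation}
If, in addition, $u\ge0$ and $\mu^n(\{u>0\})\le v_0$, then
\begin{equation}\label{E:PS}
 \int_\rn A(|\nabla u^\bullet|)\,\d\mu^n\le\int_\rn A(|\nabla u|)\,\d\mu^n .
\end{equation}
If $A$ is strictly increasing and equality holds in \eqref{E:PS}, then
$u(x)=u^\circ(\Phi(\pm x_j))$ a.e., for some $j$ and some choice of sign.
\end{proposition}

\begin{proof}
Since $A$ grows at least linearly, $|\nabla u|\in L^1(\mu^n)$. Given
$0<s_1<s_2<1$, let $G=\{u^\circ(s_2)<u<u^\circ(s_1)\}$. Then
$\mu^n(G)\le s_2-s_1$, and non-overlapping intervals give disjoint sets $G$. The
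coarea formula and \eqref{E:isoJ} yield
\[
 \int_G|\nabla u|\,\d\mu^n=\int_{u^\circ(s_2)}^{u^\circ(s_1)}P(\{u>t\})\,\d t
 \ge\bigl(u^\circ(s_1)-u^\circ(s_2)\bigr)\min_{[s_1,s_2]}J .
\]
Hence $u^\circ$ is locally absolutely continuous. By a change of variables, the
middle integral equals $\int_{s_1}^{s_2}g\,\d s$, where
$g(s)=-u^{\circ\prime}(s)P(\{u>u^\circ(s)\})$ and $0\cdot\infty=0$. Jensen's
inequality and $A(0)=0$ give
\[
 (s_2-s_1)\,A\Bigl(\frac1{s_2-s_1}\int_{s_1}^{s_2}g\,\d s\Bigr)
 \le\int_GA(|\nabla u|)\,\d\mu^n .
\]
Add these inequalities over the dyadic intervals of length $2^{-k}$ that do not
touch $0$ or $1$, and let $k\to\infty$. By the Lebesgue differentiation theorem
and Fatou's lemma,
\begin{equation}\label{E:g}
 \int_0^1A(g)\,\d s\le\int_\rn A(|\nabla u|)\,\d\mu^n .
\end{equation}
If $u^{\circ\prime}(s)<0$, then $\mu^n(\{u>u^\circ(s)\})=s$. Therefore
$g\ge-u^{\circ\prime}J$ a.e., and \eqref{E:PSJ} follows.

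Under the additional assumption, $u^\circ=0$ on $[v_0,1)$. Since $J=I$ on
$(0,v_0]$ and $\Phi'=-I(\Phi)$, the left-hand sides of \eqref{E:PSJ} and
\eqref{E:PS} agree. This proves \eqref{E:PS}.

If equality holds and $A$ is strictly increasing, then \eqref{E:g} implies that
$P(\{u>u^\circ(s)\})=I(s)$ for a.e.\ $s$ with $u^{\circ\prime}(s)<0$. By absolute
continuity, $u^\circ$ maps the set of all other $s$ to a null set.
Theorem~\ref{T:iso} then shows that $\{u>t\}$ is a coordinate half-space for
a.e.\ $t\in(0,\operatorname{ess\,sup}u)$. These half-spaces are nested, so they
have the same normal. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:conc}]
Inequality \eqref{E:PSJ} with $A(t)=(t-1)_+$ gives $-u^{\circ\prime}J\le1$ a.e.
Hence, for $s\in(0,\frac12]$,
\[
 u^\circ(s)-\med(u)\le\int_s^{1/2}\frac{\d r}{J(r)}
 \le\Phi^{-1}(s)+\int_{v_0}^{1/2}\Bigl(\frac1{J(r)}-\frac1{I(r)}\Bigr)\d r .
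\]
Take $s=\Phi(t)$.
\end{proof}

\section{Proof of Theorem~\ref{T:iso}}\label{S:iso}

Wherever $\psi$ is smooth, one has
\begin{equation}\label{E:Iode}
 I'(\Phi(t))=\psi'(t),\qquad I(\Phi(t))\,I''(\Phi(t))=-\psi''(t).
\end{equation}
We first remove the irregularities that $\psi$ may have on a bounded interval.
The tool is the usual contraction principle, as in \cite{BM}.

\begin{lemma}\label{L:reduction}
It suffices to prove Theorem~\ref{T:iso} under the additional assumption that
\begin{equation}\label{E:H3}
 \psi\in C^\infty(\R)\qquad\text{and}\qquad\psi''>0\quad\text{in $\R$}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{E:H1} and \eqref{E:Iode}, there is $v_1\in(0,\frac12)$ such that $I$ is
smooth and $I''<0$ in $(0,v_1)$. Let $m=\min_{[v_1,1-v_1]}I>0$ and
$h(s)=\frac m2(1+s(1-s))$. Choose a smooth convex function $\varrho$ with
$\varrho(y)=|y|$ for $|y|\ge\frac m4$. Then $|\varrho'|\le1$ and
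$\varrho(y)\ge|y|$. Define
\[
 \tilde I=\tfrac12\bigl(I+h-\varrho(I-h)\bigr).
\]
This function is symmetric about $\frac12$ and does not exceed $I$. It equals $I$
near $0$ and $1$, and equals $h$ in a neighbourhood of $[v_1,1-v_1]$. In
$(0,v_1)$,
\[
 2\tilde I''=(1-\varrho')I''+(1+\varrho')h''-\varrho''\,(I'-h')^2<0 .
\]
Thus $\tilde I$ is smooth in $(0,1)$, with $\tilde I''<0$ and $\tilde I>0$.

Define $\tilde\Phi$ by $\tilde\Phi^{-1}(s)=\int_s^{1/2}\d r/\tilde I(r)$, and put
$\tilde\psi=-\log\tilde I(\tilde\Phi)$. Then $\d\tilde\mu=e^{-\tilde\psi}\d t$ is
an even probability measure with tail function $\tilde\Phi$. By \eqref{E:Iode},
$\tilde\psi$ satisfies \eqref{E:H3}. Near $+\infty$ it is a translate of $\psi$,
so it also satisfies \eqref{E:H1} and \eqref{E:H2}.

The map $T=\Phi^{-1}\circ\tilde\Phi$ is a $C^1$ diffeomorphism of $\R$ that sends
$\tilde\mu$ to $\mu$, and $T'=(\tilde I/I)\circ\tilde\Phi\le1$. Let
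$T_n(x)=(T(x_1),\dots,T(x_n))$ and $\tilde E=T_n^{-1}(E)$.Then $\tilde\mu^n(\tilde E)=\mu^n(E)$. If $P(E)<\infty$ and $\nu$ is the normal
to $\partial^*E$, the area formula shows that the $\tilde\mu^n$-perimeter of
$\tilde E$ equals
\[
 \int_{\partial^*E}\bigl|(DT_n\circ T_n^{-1})\,\nu\bigr|\,e^{-\Psi}\,\d\HH^{n-1}\le P(E).
\]
Also, $T_n$ maps coordinate half-spaces to coordinate half-spaces. Since
$\tilde I=I$ near $0$, Theorem~\ref{T:iso} for $\tilde\mu$ implies it for $\mu$,
with the same $J$ and a possibly smaller $v_0$.
\end{proof}

From now on we assume \eqref{E:H3}. In particular, $\psi'$ is odd and strictly
increasing, $\psi''$ is bounded, and $I$ is strictly concave. Set
\[
 \theta(t)=-\frac{\psi'''(t)}{\psi''(t)} .
\]
By \eqref{E:H1} and \eqref{E:H2}, $\theta$ is non-increasing near infinity and
tends to $0$. Since $\psi''\to0$, we also have
\begin{equation}\label{E:theta}
 \int^\infty\theta(t)\,\d t=\infty ,
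\end{equation}
and hence $\theta>0$ near infinity.

The following estimate is the core of the proof. It will be applied with $X$
equal to one coordinate on an isoperimetric boundary, and $N$ equal to the
corresponding component of the normal.

\begin{lemma}\label{L:key}
There exists $t_0\ge1$, depending only on $\psi$, such that $0<\theta<\frac12$ in
$[t_0,\infty)$ and the following holds. Let $t\ge t_0$ and $|\lambda|\le\psi'(t)$.
Let $X$ and $N$ be real random variables with $|N|\le1$ and $\EE N^2\le\frac12$.
Assume that
\begin{equation}\label{E:stein}
 \EE\bigl[\psi'(X)g(X)\bigr]=\EE\bigl[g'(X)(1-N^2)-\lambda g(X)N\bigr]
\end{equation}
for every odd non-decreasing $g\in C^\infty(\R)$ such that $g$ and $g'$ are
bounded. Then
\begin{equation}\label{E:key}
 \EE\,\frac1{\psi''(X)}\le\frac{1-2\theta(t)}{\psi''(t)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $t\ge1$, $\Lambda=\psi'(t)$ and $\varepsilon=\frac12\psi'(1)$, so that
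$\Lambda\ge2\varepsilon$. The positive constants $c$, $C$, $C_1$, and the meaning
of ``$t$ large'', depend only on $\psi$.

\emph{Step 1.} We show that
\begin{equation}\label{E:tail}
 \EE\,e^{\varepsilon(|X|-t)_+}\le C_1 .
\end{equation}
For $k\ge1$, let $g_k(x)=k\tanh(k^{-1}\sinh\varepsilon x)$. The inequalities
$z\le\sinh z\cosh z$ and $\cosh z\le1+\sinh z$, valid for $z\ge0$, give
$0\le g_k'\le\varepsilon(1+|g_k|)$. Moreover,
\[
 \varepsilon(1-N^2)+\Lambda|N|\le2\varepsilon(1-|N|)+\Lambda|N|\le\Lambda .
\]
Thus, for $g=g_k$, the right-hand side of \eqref{E:stein} is at most
$\varepsilon+\Lambda\,\EE|g_k(X)|$. In other words,
$\EE[(\psi'(|X|)-\Lambda)\,g_k(|X|)]\le\varepsilon$. Move the contribution of
$\{|X|\le t\}$ to the right and let $k\to\infty$. Fatou's lemma gives
\begin{equation}\label{E:tail1}
 \EE\bigl[(\psi'(|X|)-\Lambda)_+\sinh(\varepsilon|X|)\bigr]
 \le\varepsilon+\max_{0\le x\le t}\,(\Lambda-\psi'(x))\,e^{\varepsilon x}.
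\end{equation}
Since $|\theta|\le\frac\varepsilon2$ outside a compact set,
\[
 \psi''(x)\le Ce^{\varepsilon|x-y|/2}\,\psi''(y)\quad\text{for $x,y\ge0$}.
\]
It follows that $\Lambda-\psi'(x)\le C\psi''(t)e^{\varepsilon(t-x)/2}$ for
$0\le x\le t$, and that $\psi''(t)e^{\varepsilon t}\ge c$. Hence the right-hand
side of \eqref{E:tail1} is at most $C\psi''(t)e^{\varepsilon t}$. It also follows
that, for $x\ge t+1$,
\[
 (\psi'(x)-\Lambda)\sinh\varepsilon x
 \ge(\psi'(t+1)-\psi'(t))\sinh\varepsilon x\ge c\,\psi''(t)e^{\varepsilon x}.
\]
These two bounds turn \eqref{E:tail1} into \eqref{E:tail}.

\emph{Step 2.} We show that, for large $t$,
\begin{equation}\label{E:bulk}
 \mathbb P\bigl(|X|<\tfrac9{10}t\bigr)\ge\tfrac15 .
\end{equation}
Fix a smooth odd non-decreasing function $\gamma$ that equals $1$ on
$[\frac12,\infty)$, and take $g(x)=\gamma(x/t)$ in \eqref{E:stein}. Since
$\psi'g\ge0$ and $\EE|N|\le2^{-1/2}$,
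\[
 \psi'(\tfrac9{10}t)\,\mathbb P\bigl(|X|\ge\tfrac9{10}t\bigr)
 \le\frac Ct+\frac\Lambda{\sqrt2}.
\]
The function $\psi'$ is positive and concave on some half-line $[x_*,\infty)$.
Therefore $\psi'(\frac9{10}t)\ge\frac{9t/10-x_*}{t-x_*}\Lambda$ for large $t$. As
$\Lambda\ge2\varepsilon$ and $\frac{10}{9\sqrt2}<\frac45$, we obtain
\eqref{E:bulk}.

\emph{Step 3.} The function $\psi''$ is positive, and eventually decreases to
$0$. Hence $\min_{[0,y]}\psi''=\psi''(y)$ for large $y$. Since $\theta$ is
eventually non-increasing, for large $t$ we get
\[
 \frac{\psi''(t)}{\psi''(x)}\le
 \begin{cases}
  e^{-t\theta(t)/10}&\text{if $|x|<\frac9{10}t$},\\
  e^{\theta(t)(|x|-t)_+}&\text{for every $x\in\R$}.
 \end{cases}
\]
For large $t$ we also have $\theta(t)\le\varepsilon$. By \eqref{E:tail},
\eqref{E:bulk} and Jensen's inequality,
\[
 \EE\,\frac{\psi''(t)}{\psi''(X)}
 \le C_1^{\theta(t)/\varepsilon}-\tfrac15\bigl(1-e^{-t\theta(t)/10}\bigr)
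 \le1+\theta(t)\Bigl(C-\tfrac1{10}\min\Bigl\{\frac t{10},\frac1{\theta(t)}\Bigr\}\Bigr).
\]
The last minimum tends to $\infty$ as $t\to\infty$. This proves \eqref{E:key}
for large $t$.
\end{proof}

We next construct $J$. By \eqref{E:Iode}, the function $I$ satisfies
$-II''=\psi''(t)$ at the point where $I'=\psi'(t)$. The gain in \eqref{E:key}
allows $J$ to be slightly more concave than that. Because of \eqref{E:theta},
this slight freedom is enough for $J$ to leave $I$ and level off at an
arbitrarily small height.

\begin{lemma}\label{L:barrier}
Let $t_0$ be as in Lemma~\ref{L:key}. There exist $v_0\in(0,\frac12)$ and a
continuous concave function $J$ on $[0,1]$, symmetric about $\frac12$, with the
following properties.
\begin{enumerate}
\item[(i)] $0<J\le I$ in $(0,1)$, and $J=I$ in $[0,v_0]$.
\item[(ii)] $J$ is $C^1$ and piecewise $C^2$ in $(0,1)$. For every $s\in(0,1)$
there exists $t\ge t_0$ such that
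\begin{equation}\label{E:barrier}
 |J'(s)|\le\psi'(t)\qquad\text{and}\qquad
 -J(s)J''(s)\le\frac{\psi''(t)}{1-\theta(t)},
\end{equation}
where $J''$ is either one-sided derivative of $J'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega_0=\max_{[0,t_0]}\psi''/\psi''(t_0)$. Given $t_1>t_0$, define, for
$\tau\ge0$,
\[
 \omega(\tau)=\begin{cases}
  \omega_0&\text{if $\tau<t_0$},\\
  1-\theta(\tau)&\text{if $t_0\le\tau<t_1$},\\
  1&\text{if $\tau\ge t_1$},
 \end{cases}
\]
and
\[
 W(\tau)=\psi(\tau)+\int_\tau^\infty(1-\omega)\psi'\,\d r,\qquad
 S(\tau)=\int_\tau^\infty\omega\,e^{-W}\d r .
\]
Then $W'=\omega\psi'$, and $W\ge\psi$ in $[t_0,\infty)$. By \eqref{E:theta},
$\int_{t_0}^{t_1}\theta\psi'\,\d r\to\infty$ as $t_1\to\infty$. Hence
$W\to\infty$ uniformly in $[0,t_0]$. In addition,
\[
 S(0)\le\omega_0t_0\,e^{-W(0)}+\frac{e^{-W(t_0)}}{\psi'(t_0)} .
\]
We may therefore fix $t_1$ so that $W\ge\psi$ in $[0,\infty)$ and $S(0)<\frac12$.

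Define $J(0)=0$ and $J(S(\tau))=e^{-W(\tau)}$ for $\tau\ge0$. Extend $J$ as a
constant to $[S(0),\frac12]$, and by symmetry to $[0,1]$. Differentiation gives
\[
 J'(S(\tau))=\psi'(\tau),\qquad
 -J(S(\tau))\,J''(S(\tau))=\frac{\psi''(\tau)}{\omega(\tau)} .
\]
Since $\psi'(0)=0$, the function $J$ is $C^1$, piecewise $C^2$ and concave.
Property \eqref{E:barrier} holds at $S(\tau)$ and $1-S(\tau)$ with
$t=\max\{\tau,t_0\}$. It holds with $t=t_0$ where $J$ is constant. For
$\tau\ge t_1$ one has $W=\psi$ and $S=\Phi$. Thus $J=I$ in $[0,v_0]$, where
$v_0=\Phi(t_1)$.

It remains to check that $J\le I$. Define $z(\tau)\ge\tau$ by
$\psi(z(\tau))=W(\tau)$. Then $z'=\omega\,\psi'(\tau)/\psi'(z)\le\omega$, and so
\[
 \Phi(z(\tau))=\int_\tau^\infty e^{-W}z'\,\d r\le S(\tau).
\]
As $I$ is increasing in $[0,\frac12]$, we conclude that
$J(S(\tau))=I(\Phi(z(\tau)))\le I(S(\tau))$. The same monotonicity gives $J\le I$
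in $[S(0),\frac12]$.
\end{proof}

We need two standard facts about the smooth density $e^{-\Psi}$. For the first,
see \cite{Mor}, and also \cite[Part III]{Mag}. For the second, see
\cite[Section~3]{RCBM}, and \cite[Chapter~17]{Mag} for the unweighted formulas on
sets of finite perimeter.

\begin{theoremalph}[Regularity]\label{TA:reg}
Let $E$ minimize $P$ among the sets of measure $\mu^n(E)\in(0,1)$. For a suitable
representative of $E$, the set $\Sigma=\partial^*E$ is a smooth embedded
hypersurface. The set $Z=\partial E\setminus\Sigma$ is closed, is empty if
$n\le7$, and has Hausdorff dimension at most $n-8$ otherwise. Moreover,
$\HH^{n-1}(\Sigma\cap B_r(x))\le C_Rr^{n-1}$ whenever $|x|\le R$ and $r\le1$.
\end{theoremalph}

On $\Sigma$ we write $\d\sigma=e^{-\Psi}\d\HH^{n-1}$. We denote the outer unit
normal by $\nu$, the second fundamental form by $\II=\nabla_\Sigma\nu$, and its
trace by $H$.

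\begin{theoremalph}[Variation formulas]\label{TA:var}
Let $E$ be as in Theorem~\ref{TA:reg}, and let $E_s$ be its image under the flow
of a vector field $Y\in C_c^\infty(\rn;\rn)$. At $s=0$,
\[
 \frac{\d}{\d s}\mu^n(E_s)=\int_\Sigma Y\cdot\nu\,\d\sigma,\qquad
 \frac{\d}{\d s}P(E_s)=\int_\Sigma(\operatorname{div}_\Sigma Y-\nabla\Psi\cdot Y)\,\d\sigma .
\]
Suppose that $H-\nabla\Psi\cdot\nu$ equals a constant $\lambda$ on $\Sigma$, that
$Y$ vanishes near $Z$, and that $Y=\varphi\nu$ on $\Sigma$ with
$\varphi\in C_c^\infty(\Sigma)$. Then the second derivative of
$P(E_s)-\lambda\mu^n(E_s)$ at $s=0$ equals
\[
 Q(\varphi)=\int_\Sigma\Bigl(|\nabla_\Sigma\varphi|^2
 -\bigl(|\II|^2+\nabla^2\Psi\,\nu\cdot\nu\bigr)\varphi^2\Bigr)\d\sigma .
\]
\end{theoremalph}

\begin{proof}[Proof of Theorem~\ref{T:iso}]
Let $J$ and $v_0$ be given by Lemma~\ref{L:barrier}. They do not depend on $n$.
Consider the functional
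\[
 \mathcal F(E)=P(E)-J(\mu^n(E))
\]
on all measurable subsets of $\rn$. A minimizing sequence has bounded perimeter.
A subsequence of its characteristic functions therefore converges in
$L^1_{\rm loc}$, and hence in $L^1(\mu^n)$. Since $P$ is lower semicontinuous and
$J$ is continuous, $\mathcal F$ attains its minimum. This minimum is at most
$\mathcal F(\emptyset)=0$.

We claim that \emph{every minimizer $E$ with $0<\mu^n(E)<1$ is a coordinate
half-space}. The theorem follows from this claim. Indeed, $\mathcal F\ge0$ on
coordinate half-spaces because $J\le I$, and $\mathcal F=0$ on sets of measure
$0$ or $1$. Hence $\min\mathcal F=0$, which is \eqref{E:isoJ} and contains
\eqref{E:iso}. A set for which equality holds in \eqref{E:iso} minimizes
$\mathcal F$, and so is a coordinate half-space.

To prove the claim, let $E$ be a minimizer with $v=\mu^n(E)\in(0,1)$, and suppose
that $E$ is not a coordinate half-space. Theorems~\ref{TA:reg} and \ref{TA:var}
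apply to $E$, and
\begin{equation}\label{E:PleJ}
 0<P(E)\le J(v).
\end{equation}

\emph{Step 1: first variation.} Put $\lambda=J'(v)$. By minimality,
\begin{equation}\label{E:first}
 \int_\Sigma(\operatorname{div}_\Sigma Y-\nabla\Psi\cdot Y)\,\d\sigma
 =\lambda\int_\Sigma Y\cdot\nu\,\d\sigma
 \quad\text{for $Y\in C_c^\infty(\rn;\rn)$}.
\end{equation}
In particular,
\begin{equation}\label{E:cmc}
 H-\nabla\Psi\cdot\nu=\lambda\quad\text{on $\Sigma$}.
\end{equation}
Fix an index $j$, and let $g$ be as in Lemma~\ref{L:key}. Take
$Y=\zeta(|x|/R)\,g(x_j)\,e_j$ in \eqref{E:first}, where $\zeta$ is smooth,
non-increasing, equal to $1$ in $[0,1]$ and to $0$ in $[2,\infty)$. Then
\[
 \operatorname{div}_\Sigma Y=\zeta(|x|/R)\,g'(x_j)(1-\nu_j^2)+O(1/R)
\]
uniformly on $\Sigma$. Let $R\to\infty$, using monotone convergence for the
non-negative term $\psi'(x_j)g(x_j)$ and dominated convergence for the others. We
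find that \eqref{E:stein} holds for $X=x_j$ and $N=\nu_j$, with respect to the
probability measure $\sigma/P(E)$ on $\Sigma$.

\emph{Step 2: choice of the coordinate.} At least two components of $\nu$ do not
vanish identically. Suppose, on the contrary, that $\nu_i\equiv0$ for all
$i\ne k$. Then $E=\{x_k\in B\}$, where $B$ is a locally finite union of intervals.
By \eqref{E:cmc}, $\psi'=\lambda$ at every left endpoint of $B$, and
$\psi'=-\lambda$ at every right endpoint. Since $\psi'$ is odd and injective, and
$B$ is not a half-line, $B$ or its complement is a bounded symmetric interval.
Thus $P(E)=2I(w/2)$ with $w\in\{v,1-v\}$. By strict concavity,
$2I(w/2)>I(w)\ge J(v)$, which contradicts \eqref{E:PleJ}.

Since $|\nu|=1$, we can therefore fix $j$ such that
\[
 0<\int_\Sigma\nu_j^2\,\d\sigma\le\tfrac12P(E).
\]
Let $t\ge t_0$ be the number associated with $s=v$ in \eqref{E:barrier}.
Lemma~\ref{L:key} and \eqref{E:PleJ} give
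\begin{equation}\label{E:harm}
 \int_\Sigma\frac{\d\sigma}{\psi''(x_j)}\le J(v)\,\frac{1-2\theta(t)}{\psi''(t)} .
\end{equation}

\emph{Step 3: second variation.} Let $J''$ denote the right derivative of $J'$.
Let $\varphi\in C_c^\infty(\Sigma)$ satisfy $\int_\Sigma\varphi\,\d\sigma>0$, and
extend $\varphi\nu$ to a field $Y$ as in Theorem~\ref{TA:var}. As $s\to0^+$,
\[
 0\le\mathcal F(E_s)-\mathcal F(E)
 =\frac{s^2}2\Bigl[Q(\varphi)-J''(v)\Bigl(\int_\Sigma\varphi\,\d\sigma\Bigr)^2\Bigr]+o(s^2).
\]
Hence
\begin{equation}\label{E:second}
 J''(v)\Bigl(\int_\Sigma\varphi\,\d\sigma\Bigr)^2\le Q(\varphi).
\end{equation}
By approximation, \eqref{E:second} holds for every Lipschitz function $\varphi$
with compact support in $\Sigma$ and positive integral.

Let $\Delta_\Psi=\Delta_\Sigma-\nabla_\Sigma\Psi\cdot\nabla_\Sigma$, an operator
that is symmetric with respect to $\sigma$. The Codazzi equations give
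$\Delta_\Sigma\nu=\nabla_\Sigma H-|\II|^2\nu$. Differentiating \eqref{E:cmc}, we
get
\[
 \nabla_\Sigma H=\II\,\nabla_\Sigma\Psi+\nabla^2\Psi\,\nu-(\nabla^2\Psi\,\nu\cdot\nu)\,\nu .
\]
The matrix $\nabla^2\Psi$ is diagonal, with entries $\psi''(x_i)$. Consequently,
\begin{equation}\label{E:jacobi}
 \Delta_\Psi\nu_j+\bigl(|\II|^2+\nabla^2\Psi\,\nu\cdot\nu\bigr)\nu_j=\psi''(x_j)\,\nu_j .
\end{equation}
Let $\eta\ge0$ be Lipschitz, with compact support in $\Sigma$. Multiplying
\eqref{E:jacobi} by $\eta^2\nu_j$ and integrating by parts, we obtain
\begin{equation}\label{E:Qeta}
 Q(\eta|\nu_j|)=Q(\eta\nu_j)
 =\int_\Sigma\bigl(|\nabla_\Sigma\eta|^2-\psi''(x_j)\eta^2\bigr)\nu_j^2\,\d\sigma .
\end{equation}

There are such functions $\eta_k$ with $0\le\eta_k\le1$, $\eta_k\to1$ in
$L^1(\sigma)$ and $\int_\Sigma|\nabla_\Sigma\eta_k|^2\,\d\sigma\to0$. The
construction is the usual one \cite{SZ}. By Theorem~\ref{TA:reg}, the compact set
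$Z\cap\overline B_{2k}$ can be covered by finitely many open balls
$B_{r_i}(z_i)$, centred on it, with $r_i\le\frac12$ and $\sum_ir_i^{n-3}$ as small
as we wish. No balls are needed if $n\le7$. Let $\eta_k$ be the minimum of $1$,
of $(2-|x|/k)_+$, and of the functions $(|x-z_i|/r_i-1)_+$. The area bound in
Theorem~\ref{TA:reg} gives
\[
 \int_\Sigma|\nabla_\Sigma\eta_k|^2\,\d\sigma+\sigma(\{\eta_k<1\})
 \le\frac{P(E)}{k^2}+\sigma(\Sigma\setminus B_k)+C_k\sum_ir_i^{n-3},
\]
with $C_k$ independent of the covering. Choose the covering so that the last term
is at most $1/k$.

Now take $\varphi=\eta_k|\nu_j|$ in \eqref{E:second}, use \eqref{E:Qeta}, and let
$k\to\infty$. Together with the Cauchy--Schwarz inequality, this gives
\[
 -J''(v)\ge\frac{\int_\Sigma\psi''(x_j)\nu_j^2\,\d\sigma}{\bigl(\int_\Sigma|\nu_j|\,\d\sigma\bigr)^2}
 \ge\Bigl(\int_\Sigma\frac{\d\sigma}{\psi''(x_j)}\Bigr)^{-1}.
\]
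By \eqref{E:harm},
\[
 -J(v)J''(v)\ge\frac{\psi''(t)}{1-2\theta(t)}>\frac{\psi''(t)}{1-\theta(t)} .
\]
This contradicts \eqref{E:barrier}, and the claim is proved.
\end{proof}

\section{Proof of Theorems~\ref{T:moser} and \ref{T:max}}

In this section $\mu=\mu_p$, with $1<p<2$. Set
\[
 a=1+\frac p\beta-p,\qquad
 U(t)=p^{-\frac1\beta}\frac{\beta}{p+\beta}\,t^{\frac pq}.
\]
Then $(\kappa U(t))^q=t^p/p$ and $U'(t)=(t^p/p)^{1/\beta}$. The number $a$ is
positive, zero or negative according as $\beta<p'$, $\beta=p'$ or $\beta>p'$. For
$c\ge1$ and large $t$, define
\[
 y_c(t)=\Bigl(\frac{t^p}p-c\log t\Bigr)^{\frac1\beta}.
\]
Taylor's formula gives
\begin{equation}\label{E:yc}
 y_c(t)=U'(t)-(1+o(1))\,\frac{c}{\beta}\,p^{1-\frac1\beta}\,t^{a-1}\log t
 \quad\text{as $t\to\infty$}.
\end{equation}

\begin{lemma}\label{L:asym}
Let $0<\beta\le p'$, $c\ge1$ and $b\ge0$. For a fixed large $T$, let
$F(t)=\int_T^ty_c\,\d r+bt^a$. Then $F(t)/U(t)\to1$ and
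\[
 (\kappa F(t))^q=\frac{t^p}p-(1+o(1))\frac{cp}\beta L(t)\quad\text{as $t\to\infty$},
\]
where $L(t)=\frac1a\log t$ if $\beta<p'$, and $L(t)=\frac12(\log t)^2$ if
$\beta=p'$.
\end{lemma}

\begin{proof}
One has $\int_T^tr^{a-1}\log r\,\d r=(1+o(1))\,t^aL(t)$. Both $bt^a$ and the
constants are $o(t^aL(t))$. Since $a-\frac pq=-p$, integration of \eqref{E:yc}
yields
\[
 \frac{F(t)}{U(t)}=1-(1+o(1))\,\frac{cp(p+\beta)}{\beta^2}\,t^{-p}L(t).
\]
Raise this to the power $q$ and multiply by $t^p/p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:moser}]
Let $u$ satisfy \eqref{E:grad} and \eqref{E:norm}. All constants below are
independent of $u$ and $n$. Put $f=-u^{\circ\prime}J$. Proposition~\ref{P:PS},
with $A=\Exp^\beta-1$, gives $\int_0^1\Exp^\beta(f)\,\d s\le M$. In particular,
$\int_0^1f\,\d s\le C$. By concavity, $J(s)\ge2J(\frac12)\min\{s,1-s\}$. Hence
\[
 \int_\rn|u-\med(u)|\,\d\mu^n=\int_0^1\min\{s,1-s\}\bigl(-u^{\circ\prime}(s)\bigr)\d s\le C,
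\]
and $|\med(u)|\le C$ under either normalization.

Fix $T\ge1$ so large that $\Phi(T)\le v_0$, and that, for every $t\geq T$, one has
$y_1(t)>0$ and $\Exp^\beta=\exp^\beta$ near $y_1(t)$. Let
$\phi=u^\circ\circ\Phi$. This function is non-decreasing, and its distribution
under $\mu$ is that of $u$. Moreover,
\[
 \phi(T)\le\med(u)+\frac1{J(\Phi(T))}\int_0^1f\,\d s\le C .
\]
Since $J=I$ in $(0,v_0]$, we have $\phi'=f\circ\Phi$ a.e.\ in $(T,\infty)$.
Therefore
\begin{equation}\label{E:1d}
 \int_T^\infty\Exp^\beta(\phi')\,\d\mu\le M .
\end{equation}
The convex function $\Exp^\beta$ lies above its tangent line at $y=y_1(t)$. Thus,
for a.e.\ $t>T$,
\[
 \phi'(t)\le y+\frac{y^{1-\beta}e^{-y^\beta}}{\beta}\Exp^\beta(\phi'(t))
 \le y_1(t)+Ct^a\Exp^\beta(\phi'(t))\,e^{-\psi(t)} .
\]
As $a\ge0$, integration and \eqref{E:1d} give
\[
 \phi(t)\le F(t)=\int_T^ty_1\,\d r+bt^a\quad\text{for $t\ge T$},
\]
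with $b$ independent of $u$ and $n$. It follows that
\[
 \int_{\{u\ge0\}}\exp^q(\kappa u)(1+u)^\delta\,\d\mu^n
 \le C+\int_T^\infty\exp^q(\kappa F)(1+F)^\delta e^{-\psi}\,\d t .
\]
Apply Lemma~\ref{L:asym} with $c=1$. If $\beta=p'$, the last integrand decays
faster than any power of $t$. If $\beta<p'$, it equals
$t^{\frac{\delta p}q-\frac p{\beta a}+o(1)}$. The integral then converges, because
\[
 \delta<\delta_*=\frac qp\Bigl(\frac p{\beta a}-1\Bigr).
\]
The same argument applies to $-u$, whose median is $-\med(u)$ by the continuity of
$u^\circ$. This proves \eqref{E:moser}.

For the converse, let $c>1$. Let $u$ be the odd function of $x_1$ that vanishes
for $|x_1|\le T$ and equals $\int_T^{x_1}y_c\,\d r$ for $x_1>T$. Its mean value and
its median vanish, and
\[
 \int_\rn\Exp^\beta(|\nabla u|)\,\d\mu^n\le1+C\int_T^\infty t^{-c}\,\d t\le M
\]
if $T$ is large. By Lemma~\ref{L:asym}, $u/U(x_1)\to1$ as $x_1\to\infty$. Hence
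the integral in \eqref{E:moser} diverges if $\kappa$ is increased. If $\beta<p'$
and $\delta>\delta_*$, choose $c>1$ with $\frac{\delta p}q-\frac{cp}{\beta a}>-1$.
The same lemma shows that the integral diverges again.

Finally, let $\beta>p'$. Since $a<0$, equation \eqref{E:yc} shows that $u-U(x_1)$
is bounded for $x_1>T$. Add to $u$ the function $K\max\{-T,\min\{x_1,T\}\}$. For
large $K$, the sum is at least $U(x_1)$ for $x_1>T$, so the integral with
$\delta=0$ is infinite. The sum satisfies \eqref{E:norm}, and it satisfies
\eqref{E:grad} for some finite $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:max}]
Condition \eqref{E:supp} implies that $\med(u)=0$. Hence Theorem~\ref{T:moser}
applies under either set of constraints. Let $\{u_k\}$ be a maximizing sequence.
By \eqref{E:grad} and \eqref{E:moser}, both $u_k$ and $\nabla u_k$ are bounded in
$L^2(\mu^n)$. By Rellich's theorem on balls, a subsequence converges a.e.\ to a
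weakly differentiable function $u$, and $\nabla u_k\rightharpoonup\nabla u$ in
$L^2(\mu^n)$.

The function $u$ is admissible. Condition \eqref{E:grad} passes to the limit by
the convexity of $\Exp^\beta$, and \eqref{E:supp} does so by Fatou's lemma. The
mean values converge, since $u_k\to u$ in $L^1(\mu^n)$. The medians converge as
well, because convergence in measure implies that $u_k^\circ\to u^\circ$ at every
point of continuity of $u^\circ$, and $u^\circ$ is continuous by
Proposition~\ref{P:PS}.

Inequality \eqref{E:moser} with some $\delta>0$ shows that the functions
$\exp^q(\kappa|u_k|)$ are uniformly integrable. By Vitali's theorem, $u$ is a
maximizer.

Assume now that \eqref{E:supp} is in force. If $u$ is admissible, then so is
$|u|^\bullet$, by \eqref{E:PS}, and the two functions give the same value in
\eqref{E:sup}. Since $|u|^\bullet$ depends on $x_1$ only, the supremum is the same
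as for $n=1$.

Let $u$ be a maximizer, and write $|u|^\bullet(x)=\phi(x_1)$. The function $\phi$
is continuous and non-decreasing, and vanishes in $(-\infty,t_v]$, where
$t_v=\Phi^{-1}(v)$. We claim that $\int_\R\Exp^\beta(\phi')\,\d\mu=M$. If not,
choose a set $B\subset(t_v,t_v+1)$ of positive Lebesgue measure on which $\phi'$
is bounded. For small $\varepsilon>0$, the function
\[
 \phi(x_1)+\varepsilon\,|B\cap(-\infty,x_1)|
\]
is admissible and gives a strictly larger value in \eqref{E:sup}. This is
impossible, and the claim follows.

Thus equality holds in \eqref{E:PS} for $|u|$, with the strictly increasing Young
function $A=\Exp^\beta-1$. By Proposition~\ref{P:PS}, $|u(x)|=\phi(\pm x_j)$ a.e.
On the open half-space where $\phi(\pm x_j)>0$, the function $u/|u|$ is weakly
differentiable and takes only the values $\pm1$. It is therefore constant, and
$u(x)=\pm\phi(\pm x_j)$.
\end{proof}

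\end{document}
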